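# Mapping class groups of compact 3-manifolds are residually finite and virtually geometrically finite

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mapping class group of every compact 3-manifold is residually finite and has a finite-index subgroup with a finite classifying space. The second statement is McCullough's Virtual Geometric Finiteness Conjecture, from Problem 3.49 of Kirby's list. The manifold may be reducible or non-orientable, and may have any boundary. The main new ingredient is that every nontrivial sphere twist survives in a finite quotient.

## Introduction

Write Mod(M) = π₀Diff(M), with no condition on orientation or boundary. For 3-manifolds this equals π₀Homeo(M), by Cerf and Hatcher. A group has *type F* if it has a finite classifying space. It is *VF*, or virtually geometrically finite, if a finite-index subgroup has type F. We abbreviate "residually finite" to *RF*.

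Banks [Ba] determined how Mod(M) changes when a point is deleted. For surfaces, the corresponding Birman sequence underlies much of the finiteness theory of mapping class groups. We use her theorem, and a framed refinement of it, to obtain that theory in dimension three.

**Theorem A.** *For every compact connected 3-manifold M, the group Mod(M) is RF and VF. If M has no boundary spheres, the same holds for the mapping class group relative to an embedded ball.*

Thus Mod(M) is finitely presented, virtually torsion-free and Hopfian. It has finite virtual cohomological dimension and solvable word problem.

**Theorem B.** *If M has no boundary spheres, then Mod(M) → Out(π₁M) × Mod(∂M) is injective on a subgroup of finite index.*

Homotopy does not imply isotopy for diffeomorphisms of closed 3-manifolds, as Friedman and Witt showed. By Theorem B it always does so within a finite-index subgroup.

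### Previous results

- McCullough [Mc] proved VF for orientable, irreducible, sufficiently large manifolds, and conjectured it in general [Ki, Problem 3.49]. Hong and McCullough [HoM] proved six of the seven conjectures in that problem for orientable manifolds, and this one in special cases. With geometrization it is known for orientable irreducible manifolds.
- Finite presentation was known for orientable manifolds [HaM], and for irreducible sufficiently large manifolds that may contain projective planes [KM].
- Boyd, Bregman and Steinebrunner [BBS1] proved Kontsevich's finiteness conjecture for orientable M, and showed that BDiff(M) has finite type. For reducible M this space is generally not aspherical.
- Antolín, Minasyan and Sisto [AMS] proved that Out(π₁M) is RF, and deduced RF of Mod(M) for orientable Haken manifolds with incompressible boundary. Guirardel and Levitt [GL1] proved VF theorems for outer automorphism groups of free products.
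- Brendle, Broaddus and Putman [BBP] split the sphere twist extension for connected sums of copies of S¹ × S².

For closed orientable M, the kernel of Mod(M) → Out(π₁M) is finite. But an extension with finite kernel can destroy both RF and virtual torsion-freeness, and mapping class groups of high-dimensional manifolds can fail to be RF [KRW]. Giulini [Gi] raised the question of RF for 3-manifolds, and identified twists about separating spheres as the obstacle. To my knowledge, RF and virtual torsion-freeness were open even for closed orientable M, and finite presentation was open for general non-orientable M.

### Outline

Section 2 shows that the twist about a ball in an orientable irreducible manifold is trivial or survives in a finite quotient. Section 3 extends this to connected sums and reduces the theorems to irreducible manifolds. Sections 4–6 treat irreducible manifolds, where the new cases are non-orientable. Manifolds with two-sided projective planes and no hierarchy are handled by singular Ricci flow.

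## 1. Tools

Manifolds are smooth, compact and connected unless stated otherwise. We write π for the fundamental group and π⁺ for its orientation-preserving subgroup. The notation M|S means M cut along S.

We use geometrization and classical 3-manifold topology [He] freely. We also use Cerf's theorem π₀Diff(D³ rel ∂) = 1, the equivalences Diff(S²) ≃ O(3) and Diff(P²) ≃ SO(3), and the following results.

**(K1)** The fundamental group π of a compact 3-manifold is RF and VF. It is also *good*: its cohomology with finite coefficients agrees with that of its profinite completion. See [AFW]; goodness rests on work of Agol, Wise and Wilton–Zalesskii. Surface groups are good too. The group Out(π) is RF [AMS, Theorem 1.3].

**(K2)** Mapping class groups of compact surfaces with marked points, orientable or not, are RF and VF (Grossman, Harer, Ivanov; see [Gr, Iv]).

For a compact hyperbolic 2-orbifold B, possibly with mirrors, let Mod(B) ≤ Out(π₁B) be the group preserving the boundary subgroups. It is commensurable with the mapping class group of a marked surface relative to some boundary circles. Diffeomorphisms supported off the boundary and singular set represent a finite-index subgroup [Fu, DG].

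**(K3)** Let P be orientable and irreducible. Then Mod(P) is VF, and is finite if π is finite. If P is closed and aspherical, Mod(P) embeds in Out(π). See [Mc, HoM].

**(K4)** Let FJ be the class of groups satisfying the full Farrell–Jones conjecture. It contains 3-manifold groups, GLₙ(ℤ), and surface mapping class groups [BB]. It is closed under subgroups, finite products, finite-index overgroups, and extensions with virtually polycyclic kernel. If G ∈ FJ is torsion-free, then the reduced projective class group of ℤG vanishes. See [Lü].

### Finiteness properties

Call a group *tame* if it lies in FJ and has a finite subnormal series with VF factors. Tameness is preserved by commensurability, finite products, and extensions with virtually polycyclic kernel. The groups in (K2) are tame.

Call a group *strongly VF* if it is virtually torsion-free and all its torsion-free finite-index subgroups have type F.

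**Lemma 1.1.** *Let G be RF.*

*(a) If A ⊲ G is strongly VF and G/A is VF, then G is VF.*

*(b) If G is tame, then it is strongly VF.*

*(c) If G acts on a contractible simplicial complex with finitely many orbits of simplices and strongly VF stabilizers, then G is strongly VF.*

*Proof.* A virtually FP group has finitely many conjugacy classes of elements of prime order [Br, IX.13.2]. In an RF group, any finite set of nontrivial conjugacy classes is avoided by some normal subgroup of finite index. So if A ⊲ G is virtually FP, some finite-index subgroup of G meets A in a torsion-free group.

(a) Shrink this subgroup until its image in G/A has type F. Extensions of groups of type F have type F.

(b) By Serre's theorem, a torsion-free virtually FP group is FP. Induction along the series, arguing as in (a), shows that G is virtually finitely presented and FP. Hence every torsion-free finite-index subgroup is finitely presented and FP. Its Wall obstruction vanishes by (K4).

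(c) An element of prime order fixes a point, by Smith theory. So G has finitely many conjugacy classes of such elements, and is virtually torsion-free. A torsion-free finite-index subgroup acts cocompactly on the barycentric subdivision with stabilizers of type F, so it has type F. ∎

We also use an elementary fact about trees.

**(T)** An automorphism of a nontrivial minimal G-tree that commutes with G is the identity, unless the tree is a line on which G acts by translations.

Indeed, its set of points of minimal displacement is an invariant subtree.

### Point pushing

Let K ≤ π be the image of the evaluation map π₁Diff(M) → π. The space of m distinct ordered points in M has fundamental group πᵐ. So the kernel of Mod(M, x₁, …, xₘ) → Mod(M) is the group πᵐ/K of *point pushes*, with K embedded diagonally.

**Lemma 1.2.** *Suppose that M has no boundary spheres.*

*(a) K = Z(π) ∩ π⁺. Hence a point push is trivial if it preserves the local orientations at the xᵢ and acts trivially on the fundamental groupoid based at these points.*

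*(b) The group πᵐ/K is tame.*

*Proof.* (a) If no boundary component is P², the equality is due to Banks [Ba, main theorem, §5 and Proposition 6.3].

Suppose there is such a component. Then K = 1 [Ba], and we must exclude a nontrivial z ∈ Z(π) ∩ π⁺. If π is finite, then M = P² × I and π⁺ = 1.

Otherwise cap off the boundary spheres of the orientation cover. The resulting manifold is prime, since z is central in its fundamental group. So π⁺ is torsion-free, and the universal cover has finitely generated homology. The involution in π coming from a boundary P² acts on this cover with a nonempty discrete fixed set, which is finite by Smith theory. The infinite group ⟨z⟩ acts freely on that set, a contradiction.

For the last assertion, the push by (g₁, …, gₘ) acts trivially on the groupoid exactly when all the gᵢ equal one central element.

(b) If K = 1, use (K1) and (K4). Otherwise M is a Seifert bundle and K contains a regular fibre [Ba]. Then π/K is a quotient of a 2-orbifold group by a central subgroup. It is therefore virtually a surface group, a free group or an abelian group. Finally, πᵐ/K maps onto (π/K)ᵐ with finitely generated abelian kernel. ∎

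## 2. The framed Birman sequence

Let Fr(M) be the bundle of tangent frames modulo ±1. This is the oriented frame bundle of TM ⊗ det TM. It is trivial, because w₂ + w₁² = 0 on a 3-manifold. So

Π := π₁Fr(M) ≅ π × ⟨ρ⟩,

where ρ has order two and rotates a frame through 2π.

Let Diff^(M) be the group of all lifts of diffeomorphisms of M to the universal cover of Fr(M). It covers Diff(M) with kernel Π. Put Mod^(M) = π₀Diff^(M). There is an exact sequence

π₁Diff(M) → Π → Mod^(M) → Mod(M) → 1.

The group Mod^(M) is the fundamental group of the homotopy quotient Fr(M)//Diff(M). It contains the mapping class group relative to a ball with index at most two, and ρ is the twist about the boundary of that ball. Also Mod^(M)/⟨ρ⟩ = Mod(M, x).

An element of a group is *visible* if it lies outside some subgroup of finite index. We call M *spinorial* if ρ ≠ 1 in Mod^(M). We say that M has **property (R)** if ρ is trivial or visible in Mod^(M).

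Cohomology in this section has 𝔽₂ coefficients. For a related use of goodness and Steenrod squares on individual manifolds, see Hughes–Ng [HN].

**Proposition 2.1.** *Let p: E → B be a smooth bundle over a connected CW complex. Suppose its fibre is a closed aspherical n-manifold with good fundamental group π. For i > 0, the class wᵢ of the vertical tangent bundle vanishes on a finite cover of E.*

*Proof.* Pull the bundle back over E and use the diagonal section. It then suffices to treat a bundle with a section, with normal bundle V, and to kill wᵢ(V) on a finite cover of B.

Let u ∈ Hⁿ(E) be the image of the Thom class of V. Fibre integration gives

p_!(Sqⁱu) = p_!(u ∪ p*wᵢ(V)) = wᵢ(V).  (1)

Write π₁E = π ⋊ A, where A = π₁B. By goodness there are characteristic finite-index subgroups π = N₀ ≥ N₁ ≥ … ≥ Nₙ such that each restriction Hʲ(N_k) → Hʲ(N_{k+1}) vanishes for j > 0. By Poincaré duality, each transfer Hʲ(N_{k+1}) → Hʲ(N_k) vanishes for j < n.

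Let E_k → E be the cover with group N_k ⋊ A. The transfer from Hⁿ(E_{k+1}) to Hⁿ(E_k) sends Serre filtration r into filtration r + 1 for every r ≥ 1. So the composite tr: Hⁿ(Eₙ) → Hⁿ(E) kills every class that vanishes on the fibre. The section lifts to Eₙ, and the Thom class of the lift transfers to u. Therefore

tr α = u for every α ∈ Hⁿ(Eₙ) that is nonzero on the fibre.  (2)

The same argument applies over any finite cover of B.

By goodness, the generator of Hⁿ(Nₙ) is inflated from some α₀ ∈ Hⁿ(Nₙ/L), with L characteristic of finite index in π. Put v = tr α₀ ∈ Hⁿ(π/L). Since Hⁿ⁺ⁱ(π) = 0, goodness gives a smaller such subgroup L′ for which Sqⁱv inflates to zero in π/L′.

Pass to a finite cover of B on which A acts trivially on π/L′. Then (g, a) ↦ gL′ is a homomorphism. It gives a map

κ: E → B(π/L′) → B(π/L).

The cover Eₙ is pulled back from B(Nₙ/L). By (2) and naturality of transfer, u = κ*v. Hence Sqⁱu = 0, and (1) finishes the proof. ∎

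**Theorem 2.2.** *Every orientable irreducible 3-manifold P has property (R). If π₁P is infinite and P is not a solid torus, then ρ is visible.*

*Proof.* If π₁P is finite, then so is Mod^(P). For a solid torus, rotation about the core shows that ρ = 1.

In the other cases, let E → B = BDiff(P) be the universal bundle and Tᵥ its vertical tangent bundle. It suffices to find a finite cover of E on which Tᵥ is spin. A spin structure then gives a finite cover of Fr(P)//Diff(P) in which ρ does not lift to a loop. We first pass to a finite cover of B on which the orientation and all boundary components are preserved.

If P is closed, apply Proposition 2.1. If ∂P is incompressible, apply it to the fibrewise double.

Otherwise ∂P has a component S of genus at least two. The class w₂(Tᵥ) vanishes on the fibre, and its image in H¹(B; H¹(P)) dies on a finite cover of B. So we may assume that w₂(Tᵥ) = p*β with β ∈ H²(B).

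Apply Proposition 2.1 to the S-subbundle. It has a finite cover E′ on which β pulls back to zero. The space E′ fibres over a finite cover B′ of B with connected fibre S′. In the Serre spectral sequence of this bundle, β = d₂y for an invariant class y ∈ H¹(S′).

It remains to extend y to the total space after a further finite cover of B′, since β then vanishes. Suppose y ≠ 0, and let J = ker(y: π₁S′ → ℤ/2). A nontrivial involution of a closed surface of genus at least two acts nontrivially on mod 3 homology. So the action

π₁E′ → Aut H₁(J; 𝔽₃)

maps π₁S′ onto a subgroup of order two, with kernel J. The preimage of this subgroup has finite index in π₁E′, contains π₁S′, and carries an extension of y. ∎

## 3. Connected sums

Throughout this section, M is not prime and has no boundary spheres.

### Sphere systems

A system Σ of disjoint spheres *fills* if each piece of M|Σ becomes irreducible when capped with balls. It is *reduced* if no piece is a ball or S² × I. Discarding trivial and duplicate spheres makes a filling system reduced. Let 𝒮 be the poset of isotopy classes of reduced filling systems, ordered by inclusion.

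The poset 𝒮 is connected. Let Σ and Σ′ be transverse filling systems. Surger a sphere S of Σ along an innermost disc of Σ′, obtaining S₁ and S₂. Then Σ ∪ S₁ ∪ S₂ fills. It still fills after S is deleted, since that only attaches a punctured ball to another piece. Repeating, we reach a system disjoint from Σ′, whose union with Σ′ fills.

It follows that all filling systems have the same capped pieces P₁, …, Pₙ other than S³. They also determine the same conjugacy classes of subgroups Gᵢ = π₁Pᵢ in

π = G₁ ∗ … ∗ Gₙ ∗ F_k.

Reduced systems have finitely many possible dual graphs, and each sphere can be glued in two ways. So Mod(M) has finitely many orbits in 𝒮.

Let ℒ be the poset, ordered by collapse, of minimal π-trees with the following properties: edge groups are trivial, the nontrivial vertex groups are the conjugates of the Gᵢ, and the other vertices have valence at least three. Its realization is the spine of the outer space of the free product. It is contractible by Culler–Vogtmann and Guirardel–Levitt [GL1, §4; GL2], whether or not the Gᵢ are indecomposable.

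The next statement is due to Hatcher for connected sums of copies of S¹ × S², and to Bregman–Tshishiku [BT] for closed orientable M.

**Proposition 3.1.** *The dual tree map 𝒮 → ℒ is an isomorphism.*

*Proof.* We show that it is bijective on the elements below, and on the elements above, any given Σ. It is then a covering of realizations. This suffices because 𝒮 is connected and ℒ is contractible.

Below Σ, filling subsystems correspond exactly to collapses within ℒ.

Above Σ, we may work in one capped piece P at a time, treating its caps as marked points. Suppose first that G = π₁P ≠ 1. A refinement of the tree at this vertex is the same as a G-invariant family of finite sets of lifted marked points, subject to three conditions:

- each set has at least two elements;
- each set is disjoint from its nontrivial translates;
- any two sets are nested or disjoint.

An additional sphere bounds a unique ball in P, and the lifts of this ball give the corresponding sets.

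Every such family is realized. For each orbit of maximal sets, join the marked points by an embedded tree of arcs in the prescribed homotopy classes. Take these trees disjoint, thicken them to balls, and place the smaller balls inside.

Now suppose two systems of balls give the same family. By uniqueness of ball embeddings, an ambient isotopy of P carries one to the other and returns each marked point to itself. We can arrange that one marked point in each outermost ball traces a null-homotopic loop, and that the points outside the balls stay fixed. Equality of the families then forces all traces to be null-homotopic. The configuration space has fundamental group Gᵐ, so the isotopy can be deformed to fix the marked points.

For P = S³ the same argument applies to compatible partitions of the marked points. ∎

### Forgetting summands

Let Γ ≤ Mod(M) be the finite-index subgroup that preserves each conjugacy class [Gᵢ], and preserves orientation if M is orientable. We construct homomorphisms

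φᵢ: Γ → Mod(Pᵢ).

For orientable M, compare the map of classifying spaces in [BBS2].

The interior of the universal cover of M is exhausted by punctured balls. To see this, take a prime decomposition of an orientable cover. By geometrization, the interiors of the universal covers of its irreducible summands are ℝ³ or S³. These are glued in a tree.

Let Mᵢ be the cover of M with group Gᵢ, with all boundary components of trivial π₁-image deleted. A *core* of Mᵢ is a compact connected submanifold that contains ∂Mᵢ, carries π₁Mᵢ isomorphically, and has a union of spheres as frontier. The i-th piece of any filling system lifts to a core.

By the previous paragraph, Mᵢ is exhausted by cores, each obtained from the last by attaching punctured balls. So there is an embedding c: Mᵢ → Pᵢ inducing an isomorphism on π₁. By irreducibility, c carries every core onto the complement of finitely many open balls.

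Since Gᵢ is its own normalizer, a diffeomorphism f representing an element of Γ has a unique lift fᵢ to Mᵢ. For a core C, extend cfᵢc⁻¹ from c(C) to a diffeomorphism of Pᵢ. By Cerf's theorem the extension is unique up to isotopy rel c(C). Let φᵢ(f) be its class.

Enlarging cores shows that φᵢ is independent of C and is a homomorphism. Isotopy extension shows that it depends only on the class of f. If f preserves a filling system, then φᵢ(f) is its capped restriction to the i-th piece.

Let Πᵢ ≤ Π be the preimage of Gᵢ, identified with π₁Fr(Pᵢ). Let Nᵢ be its normalizer in Diff^(M). The same construction on the universal covers of the frame bundles gives a locally constant homomorphism

φᵢ^: Nᵢ → Mod^(Pᵢ).

Its restriction to Πᵢ = Nᵢ ∩ Π is the natural map.

### Detecting twists

Fix Σ ∈ 𝒮. For a mod 2 cochain a on the edges of its dual graph, let tᵃ be the product of the twists about the corresponding spheres. Call a vertex *spinorial* if its capped piece is spinorial.

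**Proposition 3.2.** *Suppose every Pᵢ has property (R).*

*(a) If a is a sum of coboundaries of non-spinorial vertices, then tᵃ = 1. Otherwise tᵃ is visible in Mod(M).*

*(b) If some Pᵢ is spinorial, then ρ is visible in Mod^(M). Otherwise ρ = 1.*

*Proof.* In a punctured ball, the product of the twists about all boundary spheres is trivial. So the product of the twists about the caps of a piece equals the twist about one ball containing them all. This is trivial at a non-spinorial vertex, which proves the first assertion of (a). Removing one more ball from M and multiplying these relations proves the last assertion of (b).

The twist tᵃ acts on Π by g ↦ gρ^{a(g)}. If a is not a coboundary, tᵃ therefore acts nontrivially on the finite group H₁(Fr(M); 𝔽₂). This is the usual detection of nonseparating twists [Gl, BBP].

Now let a = δb. If b is constant on the spinorial vertices, subtracting that constant puts us in the trivial case. So suppose that b(i) = 0 and b(j) = 1 for spinorial vertices i and j. The diffeomorphism tᵃ has a lift h ∈ Diff^(M) that commutes with Π and acts as ρ^{b(v)} over the piece at each vertex v. Thus

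φᵢ^(h) = 1 and φⱼ^(ρh) = 1.  (3)

For l = i, j, choose a finite quotient of Mod^(P_l) in which ρ survives. Let Q_l be the image of Π_l in it, and put

Q = (Qᵢ × Qⱼ)/⟨(ρ, ρ)⟩.

Since Π ≅ π × ⟨ρ⟩ and π is a free product, the maps Π_l → Q extend to a homomorphism Π → Q. Its kernel L does not contain ρ.

Let U_l ≤ N_l consist of the elements that normalize L and map trivially to the chosen quotient of Mod^(P_l). It has finite index in N_l, and N_lΠ has finite index in Diff^(M). Hence

V_l = U_l L

is an open subgroup of finite index in Diff^(M). Also U_l ∩ Π ⊂ L, so V_l ∩ Π = L.

The image of Vᵢ ∩ Vⱼ in Mod(M) has finite index. Suppose it contains tᵃ. Since Vᵢ ∩ Vⱼ is open, it contains gh for some g ∈ Π. By (3), both g and gρ then lie in L. This is impossible, so tᵃ is visible.

Finally, if Pᵢ is spinorial, the same construction with Q = Qᵢ gives an open finite-index subgroup Vᵢ that misses ρ. ∎

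### Reduction to irreducible manifolds

**Theorem 3.3.** *Suppose each Pᵢ has property (R) and each Mod(Pᵢ) is RF and VF. Then M has property (R), and Mod(M) is RF and VF.*

*Proof.* Property (R) is Proposition 3.2(b). Let R be the kernel of φ = (φᵢ): Γ → ∏Mod(Pᵢ). Let T be the kernel of

R → Out(π) × Out(π⁺),

where the second map uses orientation-preserving lifts.

*Step 1: for any Σ ∈ 𝒮, the twists about Σ generate T.* These twists lie in T. Conversely, let f ∈ T. By Proposition 3.1 we may assume f(Σ) = Σ.

Some lift f̃ to the universal cover commutes with π. This lift preserves orientation. Otherwise, triviality in Out(π⁺) would give an element of π ∖ π⁺ centralizing π⁺. That element would be central in the nontrivial free product π.

By (T), f̃ acts trivially on the dual tree. So on each capped piece, f preserves the local orientations at the caps and acts trivially on the fundamental groupoid based there. It is a point push because φ(f) = 1; on S³ pieces we use Cerf's theorem. By Lemma 1.2(a), the push is trivial. Only the framings at the caps remain, so f is a product of twists about Σ.

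*Step 2: residual finiteness.* The group Γ/T embeds in Out(π) × Out(π⁺) × ∏Mod(Pᵢ), which is RF. Each nontrivial element of T is visible by Proposition 3.2. So Mod(M) is RF.

*Step 3: type VF.* The stabilizer of any Σ in Γ maps onto a finite-index subgroup of ∏Mod(Pᵢ), because diffeomorphisms fixing the caps can be glued together. Hence φ(Γ) is VF, and R has finitely many orbits of simplices in the contractible realization of 𝒮.

A finite-index subgroup R⁰ of the stabilizer R_Σ is represented by diffeomorphisms equal to the identity near Σ. Gluing point pushes gives a surjection

∏ᵥ (Gᵥ⁺)^{mᵥ}/Kᵥ → R⁰/T,

where the capped piece at v has group Gᵥ and has mᵥ caps. The argument of Step 1 shows that this map is injective. Since T is finite, R_Σ is tame by Lemma 1.2(b).

Each simplex stabilizer has finite index in some R_Σ. By Lemma 1.1(b) and (c), R is strongly VF. By Lemma 1.1(a), Γ is VF. ∎

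## 4. Homotopy and isotopy in blocks

Let X be a compact orientable irreducible 3-manifold with contractible universal cover U. We allow X to be a ball. Put 𝒪 = X, or put 𝒪 = X/τ, where τ is an orientation-reversing involution with finitely many fixed points, all interior.

The associated *block* N is 𝒪 with open cone neighbourhoods of its singular points removed. Thus ∂N consists of ∂𝒪 and one projective plane for each singular point. The group π = π₁N acts on U, and lifts of diffeomorphisms of N extend over U by coning.

Isotopies take place in N and are unconstrained on these projective planes. A τ-equivariant diffeomorphism of X gives a class in Mod(N), by blowing up the fixed points. Every class arises this way, because Diff(P²) is connected.

A block is irreducible. If X is a ball, then N is a ball or P² × I, since P² × I is the only non-orientable manifold with finite fundamental group and no boundary spheres. For the same reason, every two-sided projective plane in a block is boundary-parallel.

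**Lemma 4.1.** *A diffeomorphism f of P² × I that fixes P² × 0 pointwise is isotopic to the identity rel P² × 0.*

*Proof.* Make f the identity near both ends. Let ℓ be a projective line, and let ℓ′ be a line through the pole of ℓ. Put A = ℓ × I and A′ = ℓ′ × I.

In general position, f(A′) ∩ A consists of one spanning arc and some circles. The circles miss the arc, so they bound discs in both annuli. Remove them using irreducibility. Straighten the arc by an isotopy preserving A, rotating the top end about the pole of ℓ. The final rotation preserves ℓ′.

After cutting along A, both f(A′) and A′ are discs in a ball, with the same boundary. So we may assume f(A′) = A′. As the top end is free, we may then make f the identity near A′. Cut along A′, and apply Smale's theorem to the top disc and Cerf's theorem to the ball. ∎

The next lemma adapts Waldhausen's hierarchy argument [Wa]. Hierarchies in the presence of projective planes were studied in [Sw, KM].

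**Lemma 4.2.** *Suppose that ∂𝒪 ≠ ∅, or that π acts on a tree without a global fixed point. Let f have a lift f̃ that commutes with π and fixes ∂U pointwise. Then f is isotopic to the identity rel ∂𝒪.*

*Proof.* *Step 1: moving a surface.* Let S ⊂ N be a connected, two-sided, π₁-injective surface with ∂S ⊂ ∂𝒪, other than a sphere or projective plane. We claim that f(S) is isotopic to S rel boundary.

Put the two surfaces in general position, and remove inessential intersection circles by irreducibility. This settles the case of a disc.

Let Ŝ and Ŝ′ be their preimages in X. Since U is contractible, corresponding components are homotopic rel boundary. By [Wa, Proposition 5.4], there is a product region W between connected subsurfaces A ⊂ Ŝ and A′ ⊂ Ŝ′. Any further sheet inside W cuts off a smaller product region [Wa, §3]. So we may assume that the interior of W misses both surfaces.

If τ is present, it preserves the coorientations of Ŝ and Ŝ′. Thus W and τW lie on the same side of each surface, and cannot merely touch along a face or a corner. They are disjoint or equal.

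If they are disjoint, W embeds in N. If they are equal, τ preserves A and acts freely on it. The orbifold group of W/τ is then π₁(A/τ), which is torsion-free. So τ acts freely on W, and W/τ is a product by [He, Theorem 10.2].

In either case we have a product region in N. Pushing across it reduces the number of intersection circles or carries f(S) onto S. This proves the claim.

*Step 2: nonempty boundary.* Let h(X) be the maximal number of disjoint, pairwise nonparallel, closed incompressible surfaces of positive genus in X. It is finite by Haken's theorem. Let c(X) = Σ(2g − 1), summed over the boundary components of genus g > 0. We induct lexicographically on (h, c). If X is a ball, use Cerf's theorem or Lemma 4.1.

If ∂𝒪 is compressible, let S be a compressing disc.

Otherwise, by duality there is a class u ∈ H¹(X; ℤ) that is nonzero on ∂X. If τ is present, we can take τ*u = ±u. Then π/ker u is virtually infinite cyclic, so π acts on a simplicial line. The dual surface construction gives a two-sided π₁-injective surface in N. It can be taken to miss the boundary projective planes, whose groups fix vertices. Its preimage in X is dual to a nonzero multiple of u. So some component S has a lift whose boundary is nonzero in H₁(B), for a component B of ∂X.

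The pieces of N|S are blocks. Let X′ be a piece of X|Ŝ. Nonparallel closed incompressible surfaces in X′ remain so in X, because each component of Ŝ reaches ∂X. Hence h(X′) ≤ h(X).

In the disc case, c decreases. In the other case, none of these closed surfaces is parallel to B. Otherwise the chosen lift of S would lie in B × I, and its boundary would be null-homologous in B. So we can add a copy of B to the collection, and h(X′) < h(X).

By Step 1, assume f(S) = S. The lift f̃ fixes the boundary of each lift of S. So f|S is homotopic, and hence isotopic, to the identity rel boundary. Make f the identity near S. The hypotheses now hold in each piece, and induction applies.

*Step 3: empty boundary.* The action on a tree gives a closed dual surface. Some component S has infinite fundamental group, since otherwise π would fix a vertex. By Step 1, assume f(S) = S.

By (T), f̃ acts trivially on the tree dual to S, unless that tree is a line on which π translates. In that case N fibres with fibre S by Stallings' theorem, and an isotopy along the suspension flow makes the action trivial.

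Now f̃ preserves a lift of S and commutes with π₁S. So f|S is isotopic to the identity. Every central element of π₁S is the trace of a loop in Diff(S). We can therefore choose the isotopy so that f̃ becomes the identity on all lifts of S. Cut along S and apply Step 2. ∎

**Lemma 4.3.** *Let 𝒪 = X/τ, where (X, g₀) is closed hyperbolic and τ is an isometry. Every class in Mod(N) is represented by an isometry of 𝒪.*

*Proof.* We use the following result of Bamler and Kleiner [BK]. Singular Ricci flow assigns to each metric g on X an open set W_g ⊂ X and a metric ǧ on W_g, with these properties.

- (W_g, ǧ) is isometric to (X, g₀) minus a finite set.
- If g is hyperbolic, then (W_g, ǧ) = (X, g).
- If gₙ → g, then each compact subset of W_g eventually lies in W_{gₙ}, and ǧₙ → ǧ smoothly there.
- The assignment commutes with diffeomorphisms, by uniqueness of singular Ricci flow.

Let f be a diffeomorphism of X commuting with τ. Put g_t = (1 − t)g₀ + t f*g₀. The resulting pairs (W_t, ǧ_t) are τ-invariant.

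Let E_t be the set of isometric embeddings (W_t, ǧ_t) → (X, g₀). A local isometry from X minus a finite set to X extends over the punctures, and has degree one by volume. So every local isometry W_t → X lies in E_t, and the finite group Isom(X) acts simply transitively on E_t.

Suppose e ∈ E_t commutes with τ. Choose a τ-invariant compact set Z ⊂ W_t ∖ Fix(τ) such that e(Z) is the complement of finitely many small balls. By irreducibility, X ∖ Z is also a union of balls. In N, the regions complementary to Z/τ and to e(Z)/τ are balls and copies of P² × I.

So e|Z induces a map that extends to a diffeomorphism of N. By Cerf's theorem and Lemma 4.1, its class [e] ∈ Mod(N) does not depend on the extension. Enlarging Z shows that it does not depend on Z. Let A_t be the set of these classes.

Suppose tₙ → t. By Arzelà–Ascoli, after passing to a subsequence, the elements of E_{tₙ} converge bijectively to those of E_t, smoothly on compact sets. If eₙ → e, then the isometries eₙτeₙ⁻¹ eventually equal eτe⁻¹. So for large n, eₙ is equivariant exactly when e is. In that case [eₙ] = [e] for large n, by isotopy extension.

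Hence A_t is locally constant in t. We conclude that [f] ∈ A₁ = A₀, and A₀ consists of classes of isometries. ∎

**Theorem 4.4.** *For a block N with infinite fundamental group, Mod(N) → Out(π) × Mod(∂N) is injective. In particular, Mod(N) is RF.*

*Proof.* Let f lie in the kernel, with a lift f̃ commuting with π.

*The case ∂𝒪 = ∅.* If N is orientable, use (K3). If τ is free, then N is closed and non-orientable, so b₁(N) > 0 and Lemma 4.2 applies. If X is not geometric, π acts on its canonical JSJ tree, and Lemma 4.2 applies again.

Otherwise τ is an isometry of a geometric structure [MS, DL], with derivative −1 at a fixed point. The aspherical geometries that allow this are ℍ³, ℍ² × ℝ and 𝔼³. For ℍ³, use Lemma 4.3 and the fact that a lattice has trivial centralizer.

In the other two cases π acts isometrically on a line without a fixed point. For ℍ² × ℝ, use the second factor. For 𝔼³, the point group is Φ × {±1}, where the holonomy Φ of X is cyclic or (ℤ/2)²; it therefore preserves a line. The image of π in Isom(ℝ) surjects onto ℤ or the infinite dihedral group. So Lemma 4.2 applies.

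*The case ∂𝒪 ≠ ∅.* Make f the identity on ∂𝒪. By Lemma 4.2, it suffices to arrange that f̃ fixes ∂U.

Let S be a component of ∂𝒪, with a lift S̃ whose stabilizer is H. On S̃, the map f̃ agrees with an element g ∈ π that centralizes H. If X is a solid torus, then ∂U is connected and H = π, so we replace f̃ by g⁻¹f̃. Assume that X is not a solid torus.

Suppose S is incompressible. If g ∈ H, then g is central in π₁S and is the trace of a loop in Diff(S). An isotopy of f in a collar of S makes g = 1.

If g ∉ H, then U/H has two closed boundary components, each a deformation retract. They are homologous mod 2, so U/H is compact and has no other boundary. Hence H has index two in π and g is central. We replace f̃ by g⁻¹f̃, which fixes all of ∂U. The same argument shows that H always has index at most two in its normalizer.

Suppose S is compressible, so that χ(S) < 0. We show that g = 1. Recall that for a boundary component of a compact 3-manifold, the kernel of the map on mod 2 first homology is isotropic. In particular H is not cyclic, and any boundary component other than a sphere has nontrivial π₁-image.

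Consider the tree dual to a compressing disc for S. Its edge stabilizers are trivial. Some h ∈ H acts hyperbolically. If the boundary of the disc does not separate S, take a loop crossing it once. If it separates S, take a product of nontrivial elements from the two sides.

The edges on the axis of h are discs with boundary on S̃. Since g preserves this axis, it preserves S̃, so g ∈ Z(H). But H is a nontrivial free product. Hence g = 1. ∎

## 5. Finiteness for blocks

**Lemma 5.1.** *Let N be a block that is not a closed orientable manifold. If ∂𝒪 is incompressible or empty, then Mod(N) is tame.*

*Proof.* If X is a ball, then Mod(N) is finite. Otherwise let Y be the double of X, or X itself if X is closed. Let H be the group generated by τ and the doubling reflection, whichever are present.

Then Y is closed and aspherical, and Y/H is 𝒪 with mirrored boundary. Put Δ = π₁^{orb}(Y/H). Since H contains an orientation-reversing element, Y has neither Nil nor SL₂ geometry.

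The kernel of Mod(N) → Out(π) is finite, by Theorem 4.4 and the statement about normalizers in its proof. The folding retraction Δ → π then shows that Mod(N) → Out(Δ) has finite kernel. Also, the automorphisms of Δ that are inner on π₁Y have finite image in Out(Δ), because H¹(H; Z(π₁Y)) is finite.

If Y has hyperbolic or Sol geometry, then Out(π₁Y) is finite, and so is Mod(N).

If Y is flat, take H to act isometrically [MS]. By Bieberbach's theorem, Mod(N) maps onto Out(Δ). Up to finite kernel and finite index, Out(Δ) is the centralizer of the point group in GL₃(ℤ). This arithmetic group is VF by Borel–Serre and lies in FJ. So Mod(N) is tame.

In the remaining cases, Y is non-geometric or has geometry ℍ² × ℝ. By [MS, Theorems 8.6 and 2.2], we may assume that H preserves the JSJ decomposition and the fibrations of the Seifert pieces with hyperbolic base. Let B₁, …, B_r be the base orbifolds of the images of these pieces in Y/H. On a finite-index subgroup Γ of Mod(N), the action on Δ gives a homomorphism

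θ: Γ → ∏Mod(Bⱼ).

The kernel of θ is virtually polycyclic. By the finiteness statements above, it suffices to check this for its image in Out(π₁Y). There it follows from the standard JSJ description [Mc]:

- twists about the JSJ tori form a finitely generated abelian group;
- hyperbolic pieces and twisted I-bundles over the Klein bottle contribute finite groups;
- for each other Seifert piece, the classes acting trivially on its base form a finitely generated virtually abelian group.

The image of θ has finite index. Remove from Bⱼ a neighbourhood of its boundary and singular set, and one further disc. Call the resulting surface S. Over S, the orbifold Y/H is a bundle whose fibre is a circle or a mirrored interval. Since S is homotopy equivalent to a graph, this bundle is associated to a double cover of S.

A finite-index subgroup of Mod(S rel ∂S) lifts to that double cover, fixing its boundary pointwise. These classes therefore lift to the bundle, and extend by the identity to diffeomorphisms of N. By (K2), their images have finite index in Mod(Bⱼ).

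Since ∏Mod(Bⱼ) is tame, so is Mod(N). ∎

For compressible boundary we follow McCullough's method of disc complexes [Mc].

**Theorem 5.2.** *The mapping class group of every block N is VF.*

*Proof.* By (K3), Theorem 4.4 and Lemmas 5.1 and 1.1(b), we may assume that ∂𝒪 is compressible. Put G = Mod(N), which is RF.

A *disc system* D is a possibly empty collection of disjoint discs whose boundaries are pairwise non-isotopic and do not bound discs in ∂𝒪. Its size is bounded. By irreducibility, its isotopy class is determined by its boundary. Let G_D be its stabilizer.

Define a complex C_D. Its vertices are the isotopy classes of simple closed curves in ∂𝒪 ∖ ∂D that are null-homotopic in N|D but not in ∂(N|D). Its simplices are the sets of disjoint curves. By Dehn's lemma, a simplex σ gives a disc system D ∪ σ. Call D *complete* if C_D is empty.

*Step 1: C_D is contractible if it is nonempty.* Fix a vertex a. Given a simplicial map from a finite complex, represent the image of each vertex x by a curve b_x transverse to a. Choose these so that adjacent vertices have disjoint curves.

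A *wave* for a curve b is an arc of a, between consecutive points of a ∩ b, whose lift to the universal cover of N|D has both ends on one lift of b. The lifts of a disc bounded by b are dual to a tree, and a lifts to a loop. So b has a wave whenever it meets a. Each wave leaves and returns on the same side of b.

Among all waves of all the b_x, choose one, w, that is minimal under inclusion. Say it is a wave for b. If a neighbouring curve b′ met w, the lift of w would give a closed path in the tree of b′. Then w would contain a smaller wave. So w misses all neighbouring curves.

Surgery on b along w gives two curves null-homotopic in N|D. At least one is not null-homotopic in ∂(N|D). Replacing b by that curve gives a homotopic map with fewer intersections with a. Eventually the image lies in the star of a.

*Step 2: G has finitely many orbits of disc systems.* We claim that all complete systems containing D cut N into the same collection of manifolds, apart from balls. Use downward induction on |D|. If D is complete, further discs only cut off balls. Otherwise each completion contains a vertex of C_D, adjacent vertices lie in a common completion, and C_D is connected. This proves the claim.

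There are finitely many ways to glue a given collection of manifolds along a bounded number of discs. So there are finitely many orbits of complete systems, and hence of all systems.

*Step 3: G_D is tame if D is complete.* The pieces Nⱼ of N|D are blocks covered by Lemma 5.1. Let E be the product of their mapping class groups relative to the copies of the discs, with all boundary components preserved. Gluing maps E onto a finite-index subgroup G⁰ of G_D.

Mark the centres of those copies, and consider

ψ: E → ∏ⱼ (Mod(Nⱼ) × Mod(∂Nⱼ, marked points)).

The fibrations over the spaces of disc embeddings give two facts.

- The kernel of ψ is polycyclic. It is built from twists about the discs and the groups π₁Diff(∂Nⱼ).
- The image of ψ maps onto a finite-index subgroup of ∏Mod(Nⱼ). The kernel of this map has finite index in a product of surface point-pushing groups.

Surface point-pushing groups have subnormal series with VF factors, by the surface Birman sequences. The target of ψ lies in FJ. So the image of ψ is tame.

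Moreover ψ factors through G⁰. Suppose an element of E becomes trivial in G. It is trivial in each marked surface group, by the cutting homomorphism for surfaces. It is trivial in each Out(π₁Nⱼ), because a nontrivial free factor is its own normalizer. It is then trivial in each Mod(Nⱼ), by Theorem 4.4, Lemma 4.1 or Cerf's theorem.

Thus G⁰ maps onto a tame group with polycyclic kernel, and G_D is tame.

*Step 4.* By Lemma 1.1(b), G_D is strongly VF when D is complete. Apply Lemma 1.1(c) to the action of G_D on C_D, using downward induction. It follows that every G_D is strongly VF, including G = G_∅. ∎

## 6. Projective planes and the end of the proof

**Theorem 6.1.** *Let P be prime, with no boundary spheres. Then P has property (R), the group Mod(P) is RF and VF, and Mod(P) → Out(π) × Mod(∂P) has finite kernel.*

*Proof.* For orientable irreducible P, use (K3) and Theorems 2.2 and 4.4. For the two sphere bundles over the circle, Mod(P) is finite [Gl, KR]. So is π/K, and hence so is Mod^(P).

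Let P be irreducible and non-orientable. Choose a maximal system 𝒫 of disjoint two-sided projective planes, pairwise nonparallel and not boundary-parallel. It is unique up to isotopy [Ne]. Indeed, intersection curves of two-sided projective planes bound discs in both, and can be removed by irreducibility.

If a piece of P|𝒫 is P² × I, then P is P² × I or P² × S¹. In these cases Mod^(P) is finite, by Lemmas 4.1 and 1.2. Exclude them.

*The pieces Nⱼ are blocks.* Let Xⱼ be the orientation cover of Nⱼ with its boundary spheres capped, and extend the deck involution τ over the caps. If Xⱼ were reducible, the equivariant sphere theorem [Du] would give an essential sphere S with τS equal to or disjoint from S. If τ exchanges the sides of S, push S off itself.

Then S projects to a sphere or a two-sided projective plane in Nⱼ. The first bounds a ball and the second is boundary-parallel. In both cases S bounds a ball, a contradiction. So Xⱼ is irreducible. Its fundamental group is infinite, since Nⱼ ≠ P² × I.

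*A special block.* Suppose Xⱼ is a solid torus and τ has fixed points. A compressing disc of Nⱼ lifts to two meridian discs, which cut Xⱼ into two invariant balls. So Nⱼ is the boundary connected sum of two copies of P² × I. Rotation about an axis through the summing disc is a circle action with fixed points. It turns both boundary projective planes once.

*Gluing the blocks.* Let Γ ≤ Mod(P) be the finite-index subgroup represented by diffeomorphisms that are the identity near 𝒫 and preserve all boundary components. Let T be the finite central subgroup generated by twists about 𝒫, defined using π₁Diff(P²) = ℤ/2. Let Γⱼ ≤ Mod(Nⱼ) be the subgroup preserving all boundary components. We have maps

∏Γⱼ → Γ/T → Out(π) × Mod(∂P),

and the first is onto.

Each π₁Nⱼ is an infinite vertex group in a splitting over finite groups, so it is its own normalizer. By Theorem 4.4, the composite is injective. Thus Γ/T ≅ ∏Γⱼ, which is RF and VF. The statement about the finite kernel also follows.

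*Nontrivial elements of T are visible.* Assume 𝒫 ≠ ∅. Let P′ be the orientation cover of P with its boundary spheres capped. The planes of 𝒫 lift to a reduced filling sphere system in P′. It has the same dual graph, and its capped pieces are the Xⱼ. The homomorphism Mod(P) → Mod(P′) sends twists about planes to the corresponding sphere twists.

By Proposition 3.2 and Theorem 2.2, a product tᵃ is visible unless a is a sum of coboundaries of vertices where Xⱼ is a solid torus. In that case the circle actions on the special blocks show that tᵃ = 1 in Mod(P).

So Γ is RF. Some finite-index subgroup of Γ misses T ∖ {1}, and embeds with finite index in Γ/T. Hence Γ is VF.

*Property (R).* Now allow 𝒫 to be empty. If some Xⱼ is not a solid torus, then ρ is visible in Mod^(P′), by Theorem 2.2 and Proposition 3.2(b). The natural map Mod^(P) → Mod^(P′) shows that it is visible in Mod^(P).

Otherwise either P is a solid Klein bottle, in which case Mod^(P) is finite, or every Nⱼ is special. In the latter case the circle actions glue together, since Diff(P²) is connected. The resulting action rotates a frame at a fixed point through 2π, so ρ = 1. ∎

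**Proof of Theorem A.** Suppose first that M has no boundary spheres. By Theorems 6.1 and 3.3, Mod(M) is RF and VF, and M has property (R).

Add m ≥ 1 marked points. Let Λ be the finite-index subgroup of Mod(M, x₁, …, xₘ) that preserves their local orientations. By Lemma 1.2(a), the action on the fundamental groupoid gives an embedding

Λ → Mod(M) × (πᵐ⁻¹ ⋊ Aut(π)).

The second factor is RF, as one sees by replacing π with its characteristic finite quotients. So the marked mapping class group is RF. It is an extension of Mod(M) by the tame group πᵐ/K, so it is VF by Lemma 1.1.

The mapping class group of a manifold with boundary spheres is that of the capped manifold with an unordered set of marked points. This proves the first statement for all M.

By property (R), Mod^(M) is RF and is commensurable with Mod(M, x). This proves the statement relative to a ball. ∎

**Proof of Theorem B.** Since Mod(M) is RF, it suffices to show that the kernel is finite. For prime M this is part of Theorem 6.1.

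Otherwise intersect the kernel with the group Γ of Section 3. Each Gᵢ is its own normalizer, so φᵢ maps this intersection into the kernel of Mod(Pᵢ) → Out(Gᵢ) × Mod(∂Pᵢ), which is finite. Its image in Out(π⁺) has order at most two. So a finite-index subgroup of it lies in the finite twist group T of Theorem 3.3. ∎
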